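\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{example}{Example}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\title{Maximal Domains for Stable Matching with Contracts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which choice rules can institutions be allowed to use if a stable outcome must always exist? For many-to-one matching with contracts, this question has been open since \emph{Hatfield and Kojima} (2008). We answer it for every class of rules that contains the unit-demand rules and one further substitutable rule, under which a full-time applicant displaces two half-time applicants. Such a class guarantees stability if and only if its rules are all \emph{ascending}, or all \emph{descending}, or all \emph{essential} for a common homology theory. The theory can be rational homology, homology modulo a prime, or a Morava $K$-theory. The resulting domains are pairwise incomparable, so they are exactly the maximal ones. Each strictly contains the rules for which the cumulative offer mechanism is guaranteed to be stable, among them slot-specific priorities with capacity transfers.

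\bigskip
\noindent\textbf{JEL classification:} C62, C78, D47

\noindent\textbf{Keywords:} Market design, matching with contracts, stability, maximal domains
\end{abstract}

\section{Introduction}

Many institutions can admit the same applicant under several sets of terms. A military branch may favor cadets who agree to serve longer, and an Indian college may place a student in an open seat or a reserved seat. The choice rules of such institutions often violate the substitutes condition of \emph{Hatfield and Milgrom} (2005). Market designers have responded by building larger and larger families of rules under which stable outcomes still exist. The slot-specific priorities of \emph{Kominers and Sönmez} (2016) form one such family. \emph{Avataneo and Turhan} (2021) enlarge it to slot-specific priorities with capacity transfers (SSPwCT), with the aim of widening the designer's toolkit.

This paper determines how far a toolkit can be widened before stable outcomes cease to exist. We call a class of choice rules a \emph{domain}. It is \emph{rich} if it contains the unit-demand rules and the rule of an employer who prefers one full-time worker to two half-time workers. These rules are substitutable, so every weakening of the substitutes condition defines a rich domain.

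We find three reasons why a domain can guarantee stability. Under an \emph{ascending} rule, a branch that receives more offers can renegotiate its contracts without recalling an applicant whom it turned away and who has made no new offer. Under a \emph{descending} rule, a branch that loses offers can renegotiate without dismissing an employee whose offers all stand. Either property supports a deferred acceptance process. Under an \emph{essential} rule there may be no such process. Instead, the responses of the branch cover the cube of possible offer sets with nonzero degree, and a stable outcome exists for the reason behind Brouwer's theorem. Degree must be measured in the same way at all branches.

Our main result is that, in a rich domain, there is no other reason (Theorem 1). We then list the maximal rich domains (Theorem 2). There is one ascending domain, one descending domain, and one domain for each of countably many homology theories. Ordinary homology does not suffice: some rules are covered only by a Morava $K$-theory. Moreover, a list of rules can fail to guarantee stability even though every shorter sublist guarantees it (Theorem 3).

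The proof has three main steps. We first reduce stability to a fixed point property of products of finite partially ordered sets. We then show that many copies of one non-ascending rule and one non-descending rule can imitate arbitrarily fine subdivisions of these sets. Once both are present, only a topological obstruction can force a stable outcome to exist, and the nilpotence theorem of stable homotopy theory identifies the obstructions that survive in markets of every size. Finally, we construct choice rules that realize each possibility.

\subsection*{Related Literature}

\emph{Hatfield and Kojima} (2008) show that substitutability is not necessary for stability and that their weak substitutes condition is necessary but not sufficient. They ask for a condition that is both. Sufficient conditions include bilateral substitutability (\emph{Hatfield and Kojima}, 2010), substitutable completability (\emph{Hatfield and Kominers}, 2019), and those of \emph{Flanagan} (2014) and \emph{Zhang} (2016). The closest paper is \emph{Hatfield et al.} (2021). They characterize when a stable and strategy-proof mechanism is guaranteed to exist. They also show that \emph{observable substitutability across doctors} characterizes when the cumulative offer mechanism is guaranteed to be stable. Our question concerns stable outcomes however they are found.

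Maximal domains are known under two-unit demand (\emph{Tello}, 2016), for many-to-many matching (\emph{Hatfield and Kominers}, 2017), and for pairwise stability (\emph{Guiñazú et al.}, 2026). \emph{Doğan and Erdil} (2026) show that weak substitutes is the answer when preferences are defined coherently across all populations drawn from an infinite type space. Their footnote 4 records that the question has remained open for the standard model, which we study here.

We borrow several ideas. The ascending and descending arguments adapt Tarski's theorem, as used by \emph{Fleiner} (2003), and its multivalued version due to \emph{Smithson} (1971). Coincidences of continuous maps into cubes, and of their products, are studied by \emph{Holsztyński} (1969). Homological fixed point theorems for finite orders appear in \emph{Baclawski and Björner} (1979), \emph{Barmak et al.} (2020) and \emph{Chocano et al.} (2020), and \emph{Mertens} (1989) uses homological essentiality to refine Nash equilibrium. Our labelings are of the kind used in Tucker's lemma. Circuits built from matching markets go back to \emph{Mayr and Subramanian} (1992), and our use of subdivisions was suggested by their role in distributed computing (\emph{Herlihy and Shavit}, 1999). The nilpotence theorem is due to \emph{Devinatz et al.} (1988) and \emph{Hopkins and Smith} (1998).

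\section{Matching with Contracts Framework}

A \emph{choice rule} $C$ is defined on a finite set $X$ of contracts, each of which belongs to one agent. From every $A\subseteq X$ it selects a subset $C(A)$ with at most one contract per agent. All rules in this paper satisfy the \emph{irrelevance of rejected contracts} (IRC) condition of \emph{Aygün and Sönmez} (2013): $C(A)\subseteq A'\subseteq A$ implies $C(A')=C(A)$.

A \emph{market} has finitely many branches $b$, with rules $C^b$ on disjoint sets $X_b$. Each agent has a strict preference over her contracts and being unassigned. An \emph{outcome} $Y$ is a set of contracts with at most one per agent. Its \emph{upper set} $U(Y)$ consists of the contracts that their agents weakly prefer to their assignments in $Y$. The outcome is \textbf{stable} if its contracts are acceptable to their agents and
\[
C^b\big(U(Y)\cap X_b\big)=Y\cap X_b\quad\text{for every branch }b.
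\]
Under IRC this is the usual definition. If the equation holds, $b$ keeps $Y\cap X_b$ whichever contracts of $U(Y)$ are added to it. If it fails, its left side is a deviation that $b$ chooses and that all agents involved weakly prefer.

A \emph{domain} is a set of choice rules that is closed under renaming agents and contracts. It \textbf{guarantees stability} if every market whose branches use rules from the domain has a stable outcome. A \emph{unit-demand rule} chooses the best acceptable contract under a linear order. The \emph{splitting rule} has three contracts $x,y,z$ with different agents. It chooses $\{x\}$ if $x$ is offered, and everything offered otherwise. A domain is \textbf{rich} if it contains the unit-demand rules and the splitting rule.

\subsection{Local Markets and Gates}

Fix a rule $C$ on $X$ and a \emph{ranking} $\succ$, that is, a linear order on the contracts of each agent. For $A\subseteq X$, let $A^\circ$ consist of the contracts $x\in A$ such that all higher-ranked contracts of the same agent are also in $A$. Write $A_i^\circ$ for agent $i$'s part of it. The \emph{local market at $A$} has one branch, which uses $C$. Agents rank contracts by $\succ$ and find exactly those in $A^\circ$ acceptable. By IRC, $C(A^\circ)$ is stable in this market, but there may be other stable outcomes.

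A \emph{state} is a pair $(A,O)$ such that $O$ is the set of agents left unassigned by some stable outcome of the local market at $A$. We write $(A,O)\le(A',O')$ if
\[
A\subseteq A',\quad\text{and}\quad i\in O'\text{ whenever }i\in O\text{ and }A_i^\circ=(A')_i^\circ .
\]
Thus offers grow, and nobody is recalled without having made a new offer. This is a partial order, since it compares the sets $A$ and the numbers $2\,\#A_i^\circ+\mathbf 1_{i\in O}$ componentwise.

\begin{defn}
A \emph{gate} is a finite partially ordered set $\Gamma$ of \emph{states}, together with a finite set $N$ of \emph{wires} and a monotone (order-preserving) map $a:\Gamma\to2^N$. The gate $\Gamma(C,\succ)$ consists of the states above, with $N=X$ and $a(A,O)=A$.
\end{defn}

The \emph{product} of gates carries the product order and the disjoint union of their wires.

\subsection{Ascending, Descending and Essential Choice Rules}

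\begin{defn}
A gate is \textbf{ascending} if it has a subset $R$ with two properties. First, $a(\gamma)=\emptyset$ for some $\gamma\in R$. Second, for all $\gamma\in R$ and $A\supseteq a(\gamma)$, some $\gamma'\in R$ has $\gamma'\ge\gamma$ and $a(\gamma')=A$. It is \textbf{descending} if the same holds with $N,\subseteq,\le$ in place of $\emptyset,\supseteq,\ge$.
\end{defn}

Let $|\Gamma|$ be the order complex of $\Gamma$, that is, the space of probability vectors on $\Gamma$ whose support is a chain. Put $s_j(\gamma)=1$ if $j\in a(\gamma)$, and $s_j(\gamma)=-1$ otherwise. Taking expectations extends $s$ to a map from $|\Gamma|$ to the cube $Q=[-1,1]^N$. Let $\partial\Gamma=s^{-1}(\partial Q)$. This is the subcomplex of chains on which some $s_j$ is constant.

Let $\cK$ be the following set of homology theories: rational homology, and the Morava $K$-theory $K(p,n)$ for each prime $p$ and each height $1\le n\le\infty$. Here $K(p,\infty)$ is ordinary homology modulo $p$. The Appendices state the three facts about these theories that we use.

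\begin{defn}
For $K\in\cK$, a gate is \textbf{$K$-essential} if $s_*:K_*(|\Gamma|,\partial\Gamma)\to K_*(Q,\partial Q)$ is nonzero.
\end{defn}

For rational homology and homology modulo $p$, this is a finite problem in linear algebra.

Let $\Theta=\{\up,\dn\}\cup\cK$. We denote the families of ascending, descending and $K$-essential gates by $\cG_\up$, $\cG_\dn$ and $\cG_K$. For $\theta\in\Theta$, define the domain
\[
\cD_\theta=\{C:\ \Gamma(C,\succ)\in\cG_\theta\text{ for every ranking }\succ\}.
\]
We call its members ascending, descending or $K$-essential rules, respectively.

\begin{example}
Let $N=\{1,2\}$. Take a graph with nonadjacent vertices $1$ and $2$. The states are the empty set, the vertices and the edges, ordered by inclusion. Set $a(\gamma)=\gamma$ for $\gamma=\emptyset,\{1\},\{2\}$, and $a(\gamma)=N$ otherwise. Let $G_0$ come from the disjoint edges $\{1,3\},\{2,4\}$, and $G_1$ from the path $\{1,3\},\{2,3\}$. Both gates are ascending, with $R$ the set of all states. Neither is descending, because no state lies above both $\{1\}$ and $\{2\}$. The proof of Proposition 4 shows that $G_1$ is $K$-essential for every $K$, and $G_0$ for none.
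\end{example}

The familiar rules satisfy all of these conditions at once. Consider a sequence of offers to a branch that always holds its choice from all offers received so far. The sequence is \emph{observable} if each offer comes from an agent who is not currently held. A rule is \emph{observably substitutable across doctors} if, along every such sequence, a contract rejected at one step is chosen at the next only if its agent was being held.

\begin{prop}
A rule that is observably substitutable across doctors belongs to $\cD_\theta$ for every $\theta\in\Theta$. In particular, this holds for substitutable rules, substitutably completable rules and SSPwCT rules.
\end{prop}

\section{Guaranteeing Stability}

The more applicants the branches turn away, the more offers the rest of the market sends them. This suggests the following definition. A gate is \textbf{breakable} if there is a monotone map $h:\Gamma\to2^N$ with $h(\gamma)\ne a(\gamma)$ for all $\gamma$. A family of gates is \textbf{safe} if no finite product of its members, with repetition allowed, is breakable.

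\begin{prop}
If the gates $\Gamma(C,\succ)$ of the rules in a domain form a safe family, then the domain guarantees stability. The converse holds for rich domains.
\end{prop}

\begin{prop}
A family of gates is safe if and only if it is contained in $\cG_\theta$ for some $\theta\in\Theta$.
\end{prop}

Together, these two propositions give our main result.

\begin{thm}
Every domain $\cD_\theta$ guarantees stability. Conversely, every rich domain that guarantees stability is contained in $\cD_\theta$ for some $\theta\in\Theta$.
\end{thm}

Guaranteeing stability is a requirement on markets with any number of branches and agents. Theorem 1 replaces it by conditions on one rule at a time, stated in terms of that rule's own contracts. The only link between the rules is that they must share an index $\theta$.

\section{Maximal Domains}

We next show that no index can be dropped. We first separate the families of gates, and then turn gates into choice rules.

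\begin{prop}
If $\theta\ne\theta'$, then $\cG_\theta\not\subseteq\cG_{\theta'}$.
\end{prop}

\begin{prop}
Let $\Gamma$ be a gate whose map $a$ is onto. There is a rule $C$, which maximizes a strict preference over sets of contracts, such that for every $\theta\in\Theta$, $C\in\cD_\theta$ if and only if $\Gamma\in\cG_\theta$.
\end{prop}

The difficulty in Proposition 5 is that a rule has one gate for every ranking, and we must control all of them. Our rule works like a combination lock. It behaves like $\Gamma$ when four auxiliary agents make their offers in one particular order, and it responds monotonically otherwise.

\begin{thm}
The domains $\cD_\theta$, $\theta\in\Theta$, are pairwise incomparable. They are exactly the maximal rich domains that guarantee stability. Each strictly contains the rules that are observably substitutable across doctors.
\end{thm}

In particular, they are exactly the maximal extensions of the substitutable domain that guarantee stability.

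\begin{thm}
\emph{(a)} For every prime $p$ and $1\le n<\infty$, some rule belongs to $\cD_{K(p,n)}$ and to no other $\cD_\theta$.

\emph{(b)} For every $k\ge2$ there are $k$ rules such that any $k-1$ of them, together with all substitutable rules, guarantee stability, while all $k$ together with the substitutable rules do not.
\end{thm}

\section{Conclusions}

We have characterized the rich domains that guarantee stability in many-to-one matching with contracts, and we have listed the maximal ones. A designer may add SSPwCT rules to any rich domain that guarantees stability without losing the guarantee. Beyond the rules suited to the cumulative offer mechanism, there are infinitely many mutually incompatible directions in which to go.

The results have three limits. The necessity half of Theorem 1 uses the splitting rule, and we do not classify domains that exclude it, such as those that impose the law of aggregate demand. We make no claim that our conditions can be checked quickly. Finally, the rules of Proposition 5 are built to mark the boundary of the theory, and we do not propose them for use in practice.

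\section*{Appendices}

\paragraph{Results from homotopy theory.}
Let $\mathbb S$ be the sphere spectrum and $DF$ the Spanier--Whitehead dual of a finite spectrum $F$. We use the following facts. \emph{Ravenel} (1992) gives an exposition.
\begin{itemize}
\item[(K1)] For each $K\in\cK$, the coefficient ring is a graded field and the Künneth map is an isomorphism. A map of finite spectra is zero in $K$-homology if and only if its dual is.
\item[(K2)] Let $g$ be a map from a finite spectrum to a $p$-local spectrum. If $g$ is zero in rational homology and in $K(p,n)$-homology for all $1\le n\le\infty$, then some smash power of $g$ is null (\emph{Hopkins and Smith}, 1998, Theorem 3).
\item[(K3)] For each prime $p$ and $1\le n<\infty$, there is a finite spectrum $F_{p,n}$ whose $K$-homology is nonzero exactly for $K=K(p,m)$ with $n\le m\le\infty$. These are the type $n$ complexes of \emph{Mitchell} (1985).
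\end{itemize}

\paragraph{Basic properties of gates.}
The \emph{identity gate} $I_N$ is $2^N$ with $a$ the identity. For it, $s$ is a homeomorphism. Taking marginals gives the standard homeomorphism $|\Gamma\times\Gamma'|\cong|\Gamma|\times|\Gamma'|$. Hence the induced maps $\bar s_\Gamma:|\Gamma|/\partial\Gamma\to Q/\partial Q$ satisfy
\begin{equation}\label{smash}
\bar s_{\Gamma\times\Gamma'}=\bar s_\Gamma\wedge\bar s_{\Gamma'}.
\end{equation}
The \emph{opposite} of a gate reverses the order and complements $a$. This exchanges $\cG_\up$ and $\cG_\dn$, and it preserves products, breakability and each $\cG_K$.

A \emph{morphism} is a monotone map between gates with the same wires that preserves $a$. A \emph{labeling} is a map $\lambda:\Gamma\to N$ such that comparable states with the same label $j$ have the same sign $s_j$.

\begin{lem}
\begin{enumerate}
\item[(a)] A gate is breakable if and only if it has a labeling.
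\item[(b)] Let $\Gamma\to\Gamma'$ be a morphism. If $\Gamma'$ is breakable, so is $\Gamma$. If $\Gamma\in\cG_\theta$, then $\Gamma'\in\cG_\theta$.
\item[(c)] If the product of $\Gamma$ and an identity gate is breakable, so is $\Gamma$.
\item[(d)] Each $\cG_\theta$ contains the identity gates, is closed under products, and has no breakable member.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Given $h$, label $\gamma$ by a wire on which $h(\gamma)$ and $a(\gamma)$ differ. If $\gamma\le\gamma'$ had label $j$ and different signs, then $j\in a(\gamma')\setminus a(\gamma)$. This gives $j\in h(\gamma)\setminus h(\gamma')$, contradicting monotonicity. Conversely, given $\lambda$, put $h(\gamma)=\{\lambda(\beta):\beta\le\gamma,\ \lambda(\beta)\notin a(\beta)\}$. This map is monotone and differs from $a(\gamma)$ on the wire $\lambda(\gamma)$.

(b) Compose $h$ with the morphism, take the image of $R$, or factor $s_*$ through $K_*(|\Gamma'|,\partial\Gamma')$, as appropriate.

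(c) Let $(h_1,h_2)$ break the product. The least fixed point $B(\gamma)$ of $h_2(\gamma,\cdot)$ is monotone in $\gamma$, and $\gamma\mapsto h_1(\gamma,B(\gamma))$ breaks $\Gamma$.

(d) Identity gates clearly qualify. For products, use the product of the sets $R$, or use \eqref{smash} and (K1).

Let $\Gamma$ be ascending and $h$ monotone. Start from $\gamma_0\in R$ with $a(\gamma_0)=\emptyset$. If $a(\gamma_t)\subseteq h(\gamma_t)$, choose $\gamma_{t+1}\ge\gamma_t$ in $R$ with $a(\gamma_{t+1})=h(\gamma_t)$. Then $a(\gamma_{t+1})\subseteq h(\gamma_{t+1})$. The sets $a(\gamma_t)$ increase, so eventually $a(\gamma_t)=h(\gamma_t)$. Descending gates are handled by taking opposites.

Finally, let $\lambda$ be a labeling of a gate $\Gamma$. Define $g:|\Gamma|\to\mathbb R^N$ by $g_j(\xi)=\sum_{\lambda(\gamma)=j}\xi_\gamma s_j(\gamma)$. No terms cancel on a chain, so $g$ never vanishes. If $s_j(\xi)=\pm1$, then $s_j(\xi)g_j(\xi)\ge0$. Thus $(1-t)s+tg$ is a homotopy of maps $(|\Gamma|,\partial\Gamma)\to(\mathbb R^N,\mathbb R^N\setminus0)$ that ends in $\mathbb R^N\setminus0$. The inclusion of $(Q,\partial Q)$ in this pair is a homology isomorphism, so $s_*=0$ for every $K$.
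\end{proof}

\paragraph{Proof of Proposition 1.}
Fix a ranking and run the cumulative offer process in the local market at $A$. At each step, an agent who is not held offers her best acceptable contract among those not yet offered. By assumption, an agent who is not held stays so until she makes a new offer. So if two agents can move, each can still move after the other, and both orders give the same offer set. By Newman's diamond lemma, the final offer set $V(A)$ does not depend on the order of moves.

The upper set of $C(V(A))$ lies in $V(A)$, so this outcome is stable by IRC. Let $O(A)$ be its set of unassigned agents. If $A\subseteq A'$, a complete run at $A$ can be continued to a complete run at $A'$. An agent in $O(A)$ who gains no acceptable contract makes no further offer, so she is in $O(A')$. Hence $A\mapsto(A,O(A))$ is a morphism $I_X\to\Gamma(C,\succ)$, and Lemma 1(b) and (d) apply.

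A substitutable completion of $C$ is a substitutable choice function that agrees with $C$ whenever it chooses at most one contract per agent. Along an observable sequence, induction shows that it holds at most the latest offer of each agent. It therefore agrees with $C$, and no rejected contract returns. SSPwCT rules have such completions by Propositions 1 and 2 of \emph{Avataneo and Turhan} (2021). \qed

\paragraph{Proof of Proposition 2.}
\emph{Sufficiency.} Take a market, and let $\succ_b$ be the ranking that the agents' preferences induce on $X_b$. Call $x\in X_b$ \emph{refused} in the state $(A_b,O_b)$ if $x\in A_b^\circ$ and its agent either has a worse contract in $A_b^\circ$ or belongs to $O_b$. A refused contract stays refused in higher states.

For $z\in\prod_b\Gamma(C^b,\succ_b)$, let $h(z)$ be the set of acceptable contracts $x$ such that every better contract of the same agent at another branch is refused. This map is monotone. By safety, some $z=(A_b,O_b)_b$ has $h(z)=\bigcup_bA_b$. Choose locally stable outcomes $Y_b$ that give these states, and let $Y$ be their union.

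Fix an agent. If all her acceptable contracts are refused, she is unassigned in every $Y_b$. Otherwise, let $x\in X_b$ be her best acceptable contract that is not refused. Then $x\in h(z)$, and her better contracts are all refused, so $x\in A_b^\circ$. Since $x$ is not refused, $Y_b$ assigns her $x$ or something better. At any other branch $b'$, her contracts in $A_{b'}$ are better than $x$, by the definition of $h$. They are therefore refused, and $Y_{b'}$ leaves her unassigned.

So $Y$ is an outcome consisting of acceptable contracts. In both cases, every contract of hers in $U(Y)$ is acceptable in the relevant local market and is at least as good as her assignment there. Thus $U(Y)\cap X_b$ lies between $Y_b$ and the local upper set of $Y_b$. By IRC, $Y$ is stable.

\medskip
\emph{Necessity.} Suppose $h$ breaks $\prod_b\Gamma(C^b,\succ_b)$, where the rules $C^b$ lie in a rich domain. We construct a market without a stable outcome.

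We first represent monotone circuits. A \emph{signal} is an agent whose first choice is the branch that emits the signal and whose second choice is the branch that receives it. The signal is \emph{on} if she does not obtain her first choice. In every stable outcome, the following devices work as described.
\begin{itemize}
\item A unit-demand branch that ranks its incoming signals above its outgoing signal computes OR. With no incoming signal it gives the constant off. An agent who lists only the receiving branch gives the constant on.
\item A branch with the splitting rule copies the incoming signal $x$ to the outgoing signals $y$ and $z$.
\item For AND, two signals enter a unit-demand branch, and the lower-ranked agent lists a one-input OR branch next. She applies there exactly when both signals are on.
\end{itemize}
These devices compute every monotone map between Boolean cubes. We insert one-input OR branches where needed, so that no signal is emitted and received by the same branch.

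Now give the branches $b$ disjoint sets of agents. For an agent $i$ with contracts $x_1\succ_b\dots\succ_bx_k$, create unit-demand branches $o_0,\dots,o_k$ and give her the preference list
\[
o_0,\ x_1,\ o_1,\ x_2,\ \dots,\ x_k,\ o_k.
\]
Branch $o_j$ ranks first an incoming signal, the \emph{blocker of $x_{j+1}$}, which is omitted if $j=k$. It ranks $i$ next and an outgoing signal $w_{ij}$ last.

In a stable outcome, let $A$ be the set of contracts whose blockers are on, and let $\ell=\#A_i^\circ$. Blockers occupy $o_0,\dots,o_{\ell-1}$ but not $o_\ell$. So $i$ obtains $o_\ell$ or one of $x_1,\dots,x_\ell$. The outcome at each $b$ is therefore stable in the local market at $A\cap X_b$. This defines a state $z$ of the product. Signal $w_{ij}$ is on exactly when $x_{j+1}\in A$, or $j=\ell$ and $i\in O_b$.

These formulas define a Boolean vector $\sigma(z)=(A,w)$ for every state $z$ of the product. Looking at $w_{i\ell}$ shows that $\sigma(z)\le\sigma(z')$ implies $z\le z'$. So the monotone map $H(v)=\bigcup\{h(z):\sigma(z)\le v\}$ satisfies $H\circ\sigma=h$. Build a circuit for $H$ and feed it the signals $w$. Split its output for each contract $x$ in two. Use one copy as the blocker of $x$, and the other as the circuit's input for ``$x\in A$''. A stable outcome would now yield a state with $a(z)=H(\sigma(z))=h(z)$, which is impossible. \qed

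\paragraph{Proof of Proposition 3.}
Each $\cG_\theta$ is safe by Lemma 1(d). For the converse, take a safe family that has a non-ascending member and a non-descending member. Extend it to a maximal safe family $\cP$, regarding gates up to isomorphism. By maximality and Lemma 1(c), $\cP$ is closed under products and contains the identity gates. We show that $\cP\subseteq\cG_K$ for some $K$.

For a gate $T$, define two gates whose states are the nonempty chains $\sigma$ of $T$. The gate $T^\up$ is ordered by reverse inclusion and has $a(\sigma)=a(\min\sigma)$. The gate $T^\dn$ is ordered by inclusion and has $a(\sigma)=a(\max\sigma)$.

\begin{lem}
If $G$ is not ascending and $T^\up$ is breakable, then $T^M\times G^L$ is breakable for some $M,L$.
\end{lem}

\begin{proof}
Let $B_d$ be the set of binary strings of length at most $d$, ordered by extension. Given a monotone map $\pi:Z\to P$ of finite orders, a \emph{$d$-tree} for $\pi$ is a monotone map $\tau:B_d\to Z$ such that $\pi\tau$ sends incomparable strings to incomparable elements. In that case $\pi\tau(u)\le\pi\tau(v)$ implies $u\le v$. Indeed, if $v<u$, then $v$ has a child $v'$ incomparable to $u$, and $\pi\tau(u)\le\pi\tau(v)\le\pi\tau(v')$ is excluded.

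\emph{Step 1. For every $d$ there is $M_d$ such that, whenever a monotone $\pi:Z\to T^{M_d}$ has no $d$-tree, the gate $(Z,a\circ\pi)$ has a labeling.}

If $d=0$, then $Z$ is empty and we take $M_0=0$. For $d>0$, take $M_d=1+\#T\cdot M_{d-1}$ and write
\[
T^{M_d}=T\times\prod_{t\in T}T^{M_{d-1}},\qquad \pi=\big(\pi_0,(\pi_t)_{t\in T}\big).
\]
Call $z\in\pi_0^{-1}(t)$ \emph{branching} if it is the root of a $(d-1)$-tree for the restriction of $\pi_t$ to $\pi_0^{-1}(t)$. The other elements of $\pi_0^{-1}(t)$ carry no such tree. By induction, we can label them with the wires of the factor indexed by $t$.

For branching $z$, let $\sigma(z)=\{\pi_0(z'):z'\ge z,\ z'\text{ branching}\}$. This set is a chain. Otherwise there are branching $z',z''\ge z$ with incomparable images under $\pi_0$, and joining their trees at the root $z$ gives a $d$-tree for $\pi$. Also, $\min\sigma(z)=\pi_0(z)$, and $\sigma(z)$ shrinks as $z$ increases. So $\sigma$ is a monotone map to $T^\up$, and a labeling of $T^\up$ labels the branching elements with the wires of the first factor. The different parts of $Z$ use disjoint sets of wires, so together these labels form a labeling.

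\emph{Step 2. Let $N$ be the set of wires of $G$. For some $d$, there is a monotone $\alpha:B_d\to2^N$ that is not of the form $a\circ\tau$ with $\tau:B_d\to G$ monotone.}

The sequences $\emptyset=A_0\subsetneq\dots\subsetneq A_k\subseteq N$ form a finite tree under extension. Embed it in some $B_d$ by giving the children of each node distinct binary suffixes of equal length. Let $\alpha(u)$ be the last term of the longest sequence whose code is a prefix of $u$. If $\alpha=a\circ\tau$, the values of $\tau$ at the codes form a set $R$ as in Definition 2. But $G$ is not ascending.

\emph{Step 3.} Take $d$ and $\alpha$ from Step 2, and let $P=T^{M_d}$. Use one copy of $G$ for each of the $L$ monotone maps $\varphi:P\to2^N$, and put
\[
Z=\{(v,(\gamma_\varphi)_\varphi)\in P\times G^L:\ a(\gamma_\varphi)=\varphi(v)\text{ for all }\varphi\}.
\]
Suppose the projection $\pi:Z\to P$ had a $d$-tree $\tau$. The monotone map $\varphi(v)=\bigcup\{\alpha(u):\pi\tau(u)\le v\}$ satisfies $\varphi\pi\tau=\alpha$. So the coordinate of $\tau$ indexed by $\varphi$ would contradict Step 2.

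By Step 1, we can therefore label $Z$ with the wires of $P$. Label each state outside $Z$ by a wire, in some copy $\varphi$ of $G$, on which $a(\gamma_\varphi)$ and $\varphi(v)$ differ. As in Lemma 1(a), these labels are consistent because each $\varphi$ is monotone.
\end{proof}

\begin{lem}
If $T\in\cP$, then $T^\up,T^\dn\in\cP$.
\end{lem}

\begin{proof}
If $T^\up\notin\cP$, then $(T^\up)^m\times W$ is breakable for some $m$ and some $W\in\cP$. There is a morphism $(T^m\times W)^\up\to(T^\up)^m\times W$, which projects a chain to each factor and takes the minimum in $W$. So $(T^m\times W)^\up$ is breakable. As $\cP$ has a non-ascending member, Lemma 2 contradicts safety. For $T^\dn$, apply this argument to the opposite gates.
\end{proof}

\begin{lem}
Let $T\in\cP$ have wires $N$, and let $F:|T|\to\mathbb R^N$ be continuous. There are $\xi\in|T|$ and $\gamma\in T$ with $\xi_\gamma\ge1/\#T$ and $s_j(\gamma)F_j(\xi)\ge0$ for all $j$.
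\end{lem}

\begin{proof}
Let $T_0=T$ and $T_{k+1}=(T_k^\up)^\dn$. These gates lie in $\cP$. Maximum and minimum give morphisms $T_{k+1}\to T_k^\up\to T_k$. A \emph{path} is a sequence in which consecutive states are comparable or equal.

Take a path $u_0,u_1,\dots$ of length $\ell\ge2$ in $T_{k+1}$. We claim that the images of its endpoints in $T_k$ are joined by a path of length $\ell-1$. It suffices to show that the images of $u_0$ and $u_2$ are comparable. This is clear if $u_0,u_1,u_2$ is a monotone sequence. If $u_0,u_2\le u_1$, their images in $T_k^\up$ both belong to the chain $u_1$. If $u_0,u_2\ge u_1$, their images in $T_k$ both belong to the chain $\max u_1$. This proves the claim. Consequently, the fibers of $\rho:T_k\to T$ over incomparable states are at distance more than $k$.

For $k\ge1$, $u\in T_k$ and $\gamma\in T$, put
\[
w_\gamma(u)=\max\{0,\ 1-2\operatorname{dist}(u,\rho^{-1}(\gamma))/k\}.
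\]
The support of $w(u)$ is a chain, and $w_{\rho(u)}(u)=1$. Normalizing gives a point $\xi(u)\in|T|$ with weight at least $1/\#T$ on $\rho(u)$. Each $w_\gamma$ changes by at most $2/k$ between comparable states.

Suppose the lemma fails. By compactness there is $\varepsilon>0$, independent of $k$, such that every $u$ has a wire $j$ with $s_j(\rho(u))F_j(\xi(u))\le-\varepsilon$. Label $u$ by such a wire. For large $k$, uniform continuity makes each $F_j(\xi(\cdot))$ change by less than $2\varepsilon$ between comparable states. We then have a labeling of $T_k\in\cP$, a contradiction.
\end{proof}

\begin{lem}
If $T\in\cP$, no suspension of $\bar s_T$ is null-homotopic.
\end{lem}

\begin{proof}
Suppose otherwise. Multiplying by an identity gate suspends $\bar s_T$, so we may assume that $\bar s_T$ itself is null-homotopic. Multiply by one more identity wire to get $T'$, with $|T'|=|T|\times[-1,1]$ and cube $Q'=Q\times[-1,1]$. Collapsing all facets other than $Q\times\{-1\}$ is a homotopy equivalence $\partial Q'\to Q/\partial Q$. The null-homotopy extends the composite $\partial T'\to\partial Q'\to Q/\partial Q$ over $|T'|$. By the homotopy extension property, $s:\partial T'\to\partial Q'$ also extends over $|T'|$.

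Renaming $T'$ as $T$, we thus have a continuous $f:|T|\to\partial Q$ with $f=s$ on $\partial T$. By compactness there is $\eta\in(0,1)$ such that
\begin{equation}\label{sign}
|s_j(\zeta)|\ge1-\eta\quad\Longrightarrow\quad f_j(\zeta)s_j(\zeta)>0 .
\end{equation}
Let $\widehat T=T\times I_N\times I_N\in\cP$ and $\delta=1/\#\widehat T$. Choose $c>0$ with $e^{-4\delta c}/\delta\le\eta/2$. A point $\xi\in|\widehat T|$ has marginals $(\zeta,u,v)\in|T|\times Q\times Q$. Put $q=u-v$, and define $\zeta'\in|T|$ by making $\zeta'_\gamma$ proportional to $\zeta_\gamma e^{c\langle q,s(\gamma)\rangle}$. Apply Lemma 4 to
\[
F(\xi)=\big(q,\,-f(\zeta'),\,f(\zeta')\big).
\]
We obtain a point $\xi$ and a state $(\gamma,\mu,\nu)$ of weight at least $\delta$, where we write $\mu,\nu\in\{-1,1\}^N$. For all $j$ they satisfy
\[
s_j(\gamma)q_j\ge0,\qquad \mu_jf_j(\zeta')\le0\le\nu_jf_j(\zeta').
\]
Choose $j$ with $f_j(\zeta')=\epsilon\in\{-1,1\}$. Then $(\mu_j,\nu_j)=(-\epsilon,\epsilon)$. The support of $\xi$ is a chain, so it has no state with the pair $(\epsilon,-\epsilon)$ in these coordinates. Therefore $\epsilon q_j\le-2\delta$.

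Now $\langle q,s(\gamma)\rangle=\|q\|_1$ and $\zeta_\gamma\ge\delta$, whereas $\langle q,s(\beta)\rangle\le\|q\|_1-4\delta$ whenever $s_j(\beta)=\epsilon$. So $\zeta'$ puts weight at most $\eta/2$ on the states $\beta$ with $s_j(\beta)=\epsilon$. Hence $\epsilon s_j(\zeta')\le-1+\eta$, which contradicts \eqref{sign}.
\end{proof}

We can now finish the proof of Proposition 3. For $T\in\cP$, desuspend $\bar s_T$ to a map of finite spectra $E_T\to\mathbb S$, and let $g_T:\mathbb S\to DE_T$ be its dual. Lemma 5 gives $g_T\ne0$, and \eqref{smash} identifies $g_{T\times T'}$ with $g_T\wedge g_{T'}$.

There is a prime $p$ at which no $g_T$ localizes to zero. Otherwise, for each prime $p$ some $T(p)\in\cP$ has $g_{T(p)}$ of finite order prime to $p$. Let $T$ be the product of $T(2)$ and of the gates $T(p)$ for $p$ dividing the order of $g_{T(2)}$. The order of $g_T$ divides the order of each factor, so $g_T=0$, a contradiction.

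Fix such a prime and enumerate $\cP$ as $T^{(1)},T^{(2)},\dots$. Let $W_m=T^{(1)}\times\dots\times T^{(m)}$. Smashing with $g_{T^{(m+1)}}$ gives a map $DE_{W_m}\to DE_{W_{m+1}}$. Let $Z$ be the $p$-localization of the homotopy colimit, with the induced map $g:\mathbb S\to Z$. For each $k$, the class of $g^{\wedge k}$ in the colimit of homotopy groups is represented at stage $m$ by $g_{W_m^k}$, which is nonzero at $p$. So no smash power of $g$ is null. By (K2), $K_*g\ne0$ for some $K\in\cK$. Since $g$ factors through every $g_T$, (K1) shows that every $T\in\cP$ is $K$-essential. \qed

\paragraph{Proof of Proposition 4.}
Let $\#N\ge2$, and let $S$ be the simplicial sphere whose faces are the proper subsets of $N$. Take a finite simplicial complex $W$ with $S$ as a subcomplex. Let $G_W$ be the gate whose states are the faces of $W$, including the empty face, ordered by inclusion. Put $a(\sigma)=\sigma$ for $\sigma\in S$, and $a(\sigma)=N$ otherwise. We claim that $G_W$ is $K$-essential if and only if the inclusion $S\to W$ is zero in reduced $K$-homology.

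The space $|G_W|$ is the cone on $W$. A chain lies outside $\partial G_W$ exactly when it contains both the empty face and a face outside $S$. So $\partial G_W=W\cup\operatorname{cone}(S)$. Since $|G_W|$ and $Q$ are contractible, $G_W$ is $K$-essential exactly when $s:\partial G_W\to\partial Q$ is nonzero in reduced $K$-homology.

This map takes $\operatorname{cone}(S)$ homeomorphically onto the union of the facets where some coordinate is $-1$. It takes $W$ into the contractible union of the other facets, and the two unions meet in $s(S)$. Collapsing the second union identifies $s$ with the map $W\cup\operatorname{cone}(S)\to\Sigma S$ in the cofiber sequence of $S\to W$. The claim follows from exactness, as the reduced $K$-homology of a sphere has rank one.

In Example 1, the inclusion is a homotopy equivalence for $G_0$ and is null-homotopic for $G_1$. These two gates and their opposites settle every case in which $\theta$ or $\theta'$ is $\up$ or $\dn$.

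Any map from $\mathbb S$ to a finite spectrum is represented, after suspension, by an inclusion $S\subseteq W$ as above. To obtain it, triangulate the mapping cylinder of a simplicial approximation, leaving its end $S$ unsubdivided. Let $F$ be a finite spectrum. The unit $\mathbb S\to F\wedge DF$ is zero in $K$-homology exactly when $K_*F=0$. If $J\to\mathbb S$ is its fiber, the dual map $\mathbb S\to DJ$ is zero in $K$-homology exactly when $K_*F\ne0$. So there are gates $G^-(F)$ and $G^+(F)$ with
\begin{equation}\label{supp}
G^-(F)\in\cG_K\iff K_*F=0,\qquad G^+(F)\in\cG_K\iff K_*F\ne0 .
\end{equation}
If $K\ne K'$, exactly one of the two theories vanishes on some $F_{p,n}$. One of the gates $G^\pm(F_{p,n})$ then lies in $\cG_K\setminus\cG_{K'}$. \qed

\medskip
By Propositions 3 and 4, each $\cG_\theta$ is a maximal safe family. Therefore
\begin{equation}\label{max}
\Gamma\notin\cG_\theta\iff\Gamma^m\times W\text{ is breakable for some }m\ge1\text{ and }W\in\cG_\theta .
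\end{equation}
A product with a breakable factor is breakable. So \eqref{max} and Lemma 1(d) show that a product lies in $\cG_\theta$ if and only if each of its factors does.

\paragraph{Proof of Proposition 5.}
\emph{The rule.} There is an \emph{input agent} for each wire in $N$ and an \emph{output agent} for each state of $\Gamma$. Each has one contract, which we identify with that wire or state. There are also four \emph{auxiliary agents}. One has contracts $y,y'$. The other three share the contracts $x_1,\dots,x_L$, where $L=3\,\#\Gamma+2$, and $x_k,x_l$ belong to the same agent exactly when $k\equiv l\pmod3$. Let $X$ be the set of all these contracts. Assign distinct indices $k(\gamma)\in\{3,6,\dots,L-2\}$ to the states, and put
\begin{gather*}
Y_\gamma=\{y,x_{k(\gamma)},x_{L-1},x_L\},\\
E_2=\{x_1,x_2,x_3\},\qquad E_t=\{y',x_{t-1},x_t\}\quad(3\le t\le L-1).
\end{gather*}

A \emph{team} is a set of auxiliary contracts with at most one per agent. The \emph{barred} teams are $E_2\cup\{y\}$ and the teams $E_t\cup\{x_k\}$ with $t\ge3$ and $k\le t-2$. Each barred team has exactly one such form, and we call the corresponding $E_t$ its \emph{core}. The \emph{level} of a team is the largest $t$ such that it contains $E_t$, or $0$ if there is none.

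Given $B\subseteq N$, order the unbarred teams as follows. The teams $Y_\gamma$ with $a(\gamma)=B$ come first, by decreasing $k(\gamma)$. The others follow by decreasing level, then by decreasing size, then by a fixed tie-breaking order.

The rule $C$ accepts the set $B$ of all offered input contracts. It chooses the best unbarred team on offer under the order for $B$. If that team is some $Y_\gamma$, it \emph{excludes} the output contracts $\beta\le\gamma$. It accepts all offered output contracts that are not excluded. This rule maximizes a lexicographic preference that compares inputs, then teams, then outputs. In particular it satisfies IRC.

In a local market, call a team \emph{stable} if it is the best unbarred team within its own upper set, where $B$ is the set of acceptable input contracts. The stable outcomes consist of a stable team, all acceptable inputs, and all acceptable outputs that this team does not exclude. The \emph{key ranking} has $y\succ y'$ and $x_k\succ x_{k+3}$ for all $k\le L-3$. A local market is \emph{unlocked} if the ranking is the key ranking and all auxiliary contracts are acceptable.

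\medskip
\emph{Step 1. In an unlocked market, the stable teams are exactly the $Y_\gamma$ with $a(\gamma)=B$.}

Such a team is stable, because its upper set contains $Y_\beta$ only if $k(\beta)\le k(\gamma)$. Suppose another team $Z$ is stable. Its upper set contains $E_2$, so $Z$ has some level $t\ge2$. Since $Z$ is unbarred, the agent missing from $E_t$ is either unassigned or holds $y'$ (if $t=2$) or some $x_k$ with $k\ge t+1$ (if $t\ge3$). If $t<L-1$, the upper set of $Z$ therefore contains $E_{t+1}$. If $t=L-1$, it contains every $Y_\gamma$, and $a(\gamma)=B$ for some $\gamma$ because $a$ is onto. Either way it contains a better team, a contradiction.

\medskip
\emph{Step 2. A stable team for the other local markets.}

Let each auxiliary agent offer her best acceptable contract, if she has one. As long as the latest offers form a barred team, the agent outside its core offers her next acceptable contract, or leaves if she has none. Let $Z$ be the final team. It does not depend on $B$, and its upper set is the set $V$ of all offers made. We claim that $Z$ is stable if the market is not unlocked.

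If the initial team is unbarred, then $V=Z$, and $Z$ ranks above its proper subsets. So assume that it is barred. After core $E_2$, either the missing agent leaves or her offer $y'$ gives core $E_3$. After core $E_t$ with $t\ge3$, an offer $x_k$ keeps the core if $k\le t-2$ and gives core $E_{t+1}$ if $k=t+1<L$. Any other offer ends the process.

Let $E_t$ be the last core. If $t=2$, then $V=E_2\cup\{y\}$ and $Z=E_2$ is stable. If $t\ge3$, every $x_k\in V$ has $k\le t$, except possibly the final offer. That offer has $k\ge t+4$ or $k=t+1=L$. So no team in $V$ has level above $t$, and $Z$ is the unique largest unbarred team of level $t$ in $V$. Thus $Z$ is stable unless $V$ contains some $Y_\gamma$.

Suppose it does. The agent with contracts $y,y'$ never moves on from $y'$, so $y$ was her first offer. The initial team was then $E_2\cup\{y\}$. Since $x_{L-1},x_L\in V$, the last core is $E_{L-1}$ and the final offer is $x_L$. The cores therefore run through $E_2,\dots,E_{L-1}$. By induction, when the core becomes $E_t$ with $t\ge3$, all of $x_1,\dots,x_t$ have been offered, and the next offer must be $x_{t+1}$. So all auxiliary contracts were offered in the key order, and the market is unlocked. This proves the claim.

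We also note what happens under the key ranking. There $Z$ is never one of the $Y_\gamma$. In an unlocked market it is $E_{L-1}\cup\{x_L\}$, which employs all four auxiliary agents, as every $Y_\gamma$ does.

\medskip
\emph{Step 3. If $\Gamma\in\cG_\theta$, then $C\in\cD_\theta$.}

Fix a ranking. To $(\gamma,A')\in\Gamma\times I_{X\setminus N}$ assign a state of the local market at $a(\gamma)\cup A'$. Use the team $Y_\gamma$ if that market is unlocked, and the team $Z$ of Step 2 otherwise. We check that this map is monotone.

An agent with no acceptable contract stays unassigned until she gains one. This covers the input agents. If an auxiliary agent leaves in Step 2, longer lists for the other agents do not change the process. So she too stays unassigned until her own list grows.

For the output agents, it suffices that the excluded set grows with $(\gamma,A')$. Under the key ranking, this set is empty until the market is unlocked, and it is then $\{\beta:\beta\le\gamma\}$. Under any other ranking, it is nonempty only if $Z$ has four members, and then longer lists do not change $Z$.

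We thus have a morphism $\Gamma\times I_{X\setminus N}\to\Gamma(C,\succ)$, and Lemma 1(b) and (d) apply.

\medskip
\emph{Step 4. If $\Gamma\notin\cG_\theta$, then $C\notin\cD_\theta$.}

Let $\Gamma^*$ be the gate of $C$ under the key ranking. By Step 1, in a state $(A,O)$ with $X\setminus N\subseteq A$, the unassigned output agents form the set $\{\beta:\beta\le\gamma\}$ for a unique $\gamma$. This $\gamma$ has $a(\gamma)=A\cap N$ and depends monotonically on the state.

By \eqref{max}, some $\Gamma^m\times W$ with $W\in\cG_\theta$ has a labeling. Pull it back to those states of $(\Gamma^*)^m\times W$ in which every copy of $\Gamma^*$ has $X\setminus N\subseteq A$. Label each remaining state by a contract of $X\setminus N$ that is missing from $A$ in some copy. These further labels occur only with sign $-1$, so we obtain a labeling. By \eqref{max}, $\Gamma^*\notin\cG_\theta$. \qed

\paragraph{Proof of Theorem 2.}
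A gate whose map $a$ is not onto is broken by a constant map. So Proposition 5 applies to every gate in every $\cG_\theta$. With Proposition 4, it shows that the domains $\cD_\theta$ are pairwise incomparable. By Proposition 1, each is rich and contains the rules that are observably substitutable across doctors. Incomparability makes this containment strict. Theorem 1 now shows that each $\cD_\theta$ is maximal and that there is no other maximal rich domain. \qed

\paragraph{Proof of Theorem 3.}
Let $H$ be the product of $G_1$ and its opposite. It lies in every $\cG_K$, and in neither $\cG_\up$ nor $\cG_\dn$. For (a), apply Proposition 5 to $H\times G^+(F_{p,n})\times G^-(F_{p,n+1})$ and use \eqref{supp}.

For (b), take distinct primes $p_1,\dots,p_k$, and let $C_j$ be the rule that Proposition 5 gives for $H\times G^+(\bigvee_{l\ne j}F_{p_l,1})$. Then $C_j\in\cD_\theta$ exactly when $\theta=K(p_l,n)$ for some $l\ne j$ and some $n$. All of these rules other than $C_j$ lie in $\cD_{K(p_j,\infty)}$, but no $\cD_\theta$ contains all $k$. Theorem 1 and Proposition 1 complete the proof. \qed

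\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{2pt}

Avataneo, M., and B. Turhan (2021). Slot-specific priorities with capacity transfers. \emph{Games Econ. Behav.} 129. Numbering refers to the September 2020 arXiv version.

Aygün, O., and T. Sönmez (2013). Matching with contracts: Comment. \emph{Amer. Econ. Rev.} 103.

Baclawski, K., and A. Björner (1979). Fixed points in partially ordered sets. \emph{Adv. Math.} 31.

Barmak, J. A., M. Mrozek, and T. Wanner (2020). A Lefschetz fixed point theorem for multivalued maps of finite spaces. \emph{Math. Z.} 294.

Chocano, P. J., M. A. Morón, and F. R. Ruiz del Portal (2020). Coincidence theorems for finite topological spaces. arXiv:2010.12804.

Devinatz, E. S., M. J. Hopkins, and J. H. Smith (1988). Nilpotence and stable homotopy theory I. \emph{Ann. of Math.} 128.

Doğan, B., and A. Erdil (2026). Matching with attributes. arXiv:2612.39028.

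Flanagan, F. X. (2014). Relaxing the substitutes condition in matching markets with contracts. \emph{Econ. Letters} 123.

Fleiner, T. (2003). A fixed-point approach to stable matchings and some applications. \emph{Math. Oper. Res.} 28.

Guiñazú, N., N. Juarez, P. Manasero, P. Neme, and J. Oviedo (2026). Pseudo-substitutability: A maximal domain for pairwise stability in matching markets with contracts. arXiv:2604.18299.

Hatfield, J. W., and F. Kojima (2008). Matching with contracts: Comment. \emph{Amer. Econ. Rev.} 98.

Hatfield, J. W., and F. Kojima (2010). Substitutes and stability for matching with contracts. \emph{J. Econ. Theory} 145.

Hatfield, J. W., and S. D. Kominers (2017). Contract design and stability in many-to-many matching. \emph{Games Econ. Behav.} 101.

Hatfield, J. W., and S. D. Kominers (2019). Hidden substitutes. Working paper.

Hatfield, J. W., S. D. Kominers, and A. Westkamp (2021). Stability, strategy-proofness, and cumulative offer mechanisms. \emph{Rev. Econ. Stud.} 88.

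Hatfield, J. W., and P. R. Milgrom (2005). Matching with contracts. \emph{Amer. Econ. Rev.} 95.

Herlihy, M., and N. Shavit (1999). The topological structure of asynchronous computability. \emph{J. ACM} 46.

Holsztyński, W. (1969). On the composition and products of universal mappings. \emph{Fund. Math.} 64.

Hopkins, M. J., and J. H. Smith (1998). Nilpotence and stable homotopy theory II. \emph{Ann. of Math.} 148.

Kominers, S. D., and T. Sönmez (2016). Matching with slot-specific priorities: Theory. \emph{Theor. Econ.} 11.

Mayr, E. W., and A. Subramanian (1992). The complexity of circuit value and network stability. \emph{J. Comput. System Sci.} 44.

Mertens, J.-F. (1989). Stable equilibria: A reformulation, Part I. \emph{Math. Oper. Res.} 14.

Mitchell, S. A. (1985). Finite complexes with $A(n)$-free cohomology. \emph{Topology} 24.

Ravenel, D. C. (1992). \emph{Nilpotence and Periodicity in Stable Homotopy Theory}. Princeton University Press.

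Smithson, R. E. (1971). Fixed points of order preserving multifunctions. \emph{Proc. Amer. Math. Soc.} 28.

Tello, B. (2016). Matching with contracts, substitutes and two-unit demand. \emph{Econ. Letters} 146.

Zhang, J. (2016). On sufficient conditions for the existence of stable matchings with contracts. \emph{Econ. Letters} 145.
\par}

\end{document}
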